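\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lie}[1]{\mathfrak{#1}}
\newcommand{\BL}{\mathbf{BL}}
\newcommand{\BLloc}{\mathbf{BL}^{\mathrm{loc}}}
\newcommand{\BLg}{\mathbf{BL}^{\mathrm{gauss}}}
\newcommand{\Nor}{\operatorname{Nor}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dd}{\mathrm{d}}

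\begin{document}

\title[Brascamp--Lieb inequalities]{The Brascamp--Lieb inequality on locally compact groups: finiteness and the best constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Brascamp--Lieb constant of an arbitrary finite family of homomorphisms of an arbitrary locally compact group.
The constant is infinite unless certain intersections of kernels are compact and a rank condition holds on compact-by-$\Z^n$ subgroups.
When these conditions hold, it is the supremum of euclidean gaussian constants attached to compact subgroups.
The main step shows that H\"older's inequality reduces every Brascamp--Lieb inequality, without loss in the constant, to one on a compact-by-nilpotent normal subgroup.
For connected Lie groups and for totally disconnected groups the answer takes a simpler form.
This extends the results of Bennett and Cowling for abelian groups and those of Cowling, Li and Liang for compact and homogeneous Lie groups.
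\end{abstract}

\maketitle

\section{Introduction}

A Brascamp--Lieb inequality \cite{BL76} bounds the integral of a product of functions, each composed with a homomorphism, by a product of Lebesgue norms.
The two basic problems are to decide when such an inequality holds and to find its best constant.
Both have been solved for abelian groups and, recently, for compact Lie groups and homogeneous Lie groups.
In this paper we solve them for all locally compact groups.
No assumption of unimodularity, amenability, connectedness or countability is made.

We begin with the definitions, then review earlier work and state our results.
Groups are Hausdorff and carry left Haar measures, and homomorphisms are continuous.
Lie groups may have any number of components, so discrete groups are Lie groups.

\begin{defn}
A \emph{datum} consists of locally compact groups $G, G_1,\dots,G_J$, homomorphisms $\sigma_j\colon G\to G_j$ and indices $p_j\in[1,\infty)$.
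Put $c_j=1/p_j$.
The \emph{Brascamp--Lieb constant} $\BL(G)$ is the least $B\in(0,\infty]$ such that
\begin{equation}\label{eq:BL}
\int_G\prod_j f_j(\sigma_j(x))^{c_j}\,\dd x\le B\prod_j\Bigl(\int_{G_j}f_j\Bigr)^{c_j}
\end{equation}
for all nonnegative $f_j\in C_c(G_j)$.
The datum is \emph{regular} if every $\sigma_j$ is open and surjective.
\end{defn}

Replacing $f_j$ by $|f_j|^{p_j}$ gives the usual formulation with $L^{p_j}$ norms.
An index $p_j=\infty$ may be deleted without changing the constant.
If $\BL(G)$ is finite, then every $\sigma_j$ is open, and we may replace $G_j$ by $\sigma_j(G)$; see \cite[Section 3]{CLL26} or Lemma \ref{lem:regular}.
Hence nothing is lost by considering regular data.
The indices never change, and subgroups, quotients and Lie algebras always carry the induced maps, so we name a datum by its domain.

For a \emph{linear datum}, given by surjective linear maps $\ell_j\colon W\to W_j$ of finite-dimensional real vector spaces, put
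\[
\delta(V)=\dim V-\sum_j c_j\dim \ell_j(V)
\]
for subspaces $V$ of $W$.
The \emph{codimension condition} is that $\delta(V)\le\delta(W)$ for all $V$, and the \emph{scaling condition} is that $\delta(W)=0$.
Bennett, Carbery, Christ and Tao \cite{BCCT08} proved that $\BL(W)$ is finite exactly when both hold; we call the two together the \emph{BCCT conditions}.
Lieb \cite{Lieb90} had shown that gaussians determine the constant:
\[
\BL(W)^2=\sup_{A_j>0}\frac{\prod_j(\det A_j)^{c_j}}{\det\bigl(\sum_jc_j\ell_j^*A_j\ell_j\bigr)} .
\]
The best constant on shrinking neighbourhoods of $0$ is (see Section \ref{sec:prelim})
\begin{equation}\label{eq:tri}
\BLloc(W)=
\begin{cases}
\infty&\text{if the codimension condition fails},\\
\BL(W)&\text{if the BCCT conditions hold},\\
0&\text{otherwise}.
\end{cases}
\end{equation}

Finitely generated abelian groups were treated in \cite{BCCT10, CDKSY, Chr13}: finiteness is governed by ranks, and the constant by finite subgroups.
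Bennett and Jeong \cite{BJ22} dealt with compact abelian Lie groups and finite groups, and raised the question of noncommutative groups in general.
Bennett and Cowling \cite{BC24} then settled the case of locally compact abelian groups; for vector spaces over local fields, see also Johnsrude \cite{Joh26}.

The work closest to ours is that of Cowling, Li and Liang \cite{CLL26}.
For compact Lie groups, they proved that finiteness is equivalent to the codimension condition and that the constant is attained on an open subgroup.
For homogeneous groups and maps that respect the dilations, they proved that the constant is that of the Lie algebra.
They also showed that Heisenberg-like groups support only H\"older inequalities.
In another direction, Wu and Yang \cite{WY26} have found the sharp constant in Young's inequality on second countable locally compact groups.
That is a different problem from ours, because $(x,y)\mapsto x^{-1}y$ is a homomorphism only on abelian groups.

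Our formula for the constant combines gaussians with compact subgroups.

\begin{defn}
Let $\mathcal K(G)$ be the set of compact subgroups $K$ of $G$ such that the normaliser $\Nor(K)$ is open and $\Nor(K)/K$ is a Lie group.
For a regular datum and $K\in\mathcal K(G)$, differentiating the maps
\[
\Nor(K)/K\to\sigma_j(\Nor(K))/\sigma_j(K)
\]
gives a linear datum $\Lie g^K$.
We restrict the Haar measures of $G$ and $G_j$, push them forward to these quotients, and normalise Lebesgue measures so that the exponential maps have Jacobian $1$ at $0$.
The \emph{gaussian constant} of the datum is
\[
\BLg(G)=\sup_{K\in\mathcal K(G)}\BLloc(\Lie g^K).
\]
\end{defn}

Thus $\BLg(G)$ comes from gaussians that concentrate on compact subgroups.
If $K$ is compact and open, then $\Lie g^K=\{0\}$ and $\BLloc(\Lie g^K)$ is equal to
\[
\rho(K)\coloneqq\frac{|K|}{\prod_j|\sigma_j(K)|^{c_j}} .
\]

There are two obstructions at infinity that these inputs do not detect.
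For $S\subseteq\{1,\dots,J\}$, put
\[
c(S)=\sum_{j\in S}c_j
\qquad\text{and}\qquad
G^S=\bigcap_{j\notin S}\ker\sigma_j ,
\]
where an empty intersection is $G$.
If a group $A$ has a compact normal subgroup with quotient $\R^a\times\Z^b$, we write $\gamma(A)=a+b$, as in \cite{BC24}; this is the degree of polynomial growth of $A$.
When $a=0$, we say that $A$ is \emph{compact-by-$\Z^b$}.

\begin{defn}
The \emph{compactness condition} is that $G^S$ is compact whenever $c(S)<1$.
The \emph{rank condition} is that
\begin{equation}\label{eq:rank}
\gamma(A)\le\sum_jc_j\,\gamma\bigl(\overline{\sigma_j(A)}\bigr)
\end{equation}
for every $n$ and every closed compact-by-$\Z^n$ subgroup $A$ of $G$.
\end{defn}

Here is our main result.

\begin{thmA}
Let $G$ be a regular datum of locally compact groups.
If the compactness and rank conditions hold, then
\[
\BL(G)=\BLg(G).
\]
If either condition fails, then $\BL(G)=\infty$.
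\end{thmA}

Hence $\BL(G)$ is finite if and only if the two conditions hold and $\BLg(G)$ is finite.
None of these three requirements may be omitted, and it is not enough to impose \eqref{eq:rank} on abelian subgroups; see Examples \ref{ex:1} and \ref{ex:2}.

The proof rests on a general form of the extinction phenomenon found in \cite{CLL26}.
Call a regular datum a \emph{H\"older datum} if there is a set $S$ with $c(S)\ge1$ such that $\sigma_j$ is bijective for all $j\in S$, the group $G_k$ is discrete for all $k\notin S$, and $G$ is discrete if $c(S)>1$.
For such a datum, \eqref{eq:BL} amounts to H\"older's inequality, and the constant is $1$ for the natural Haar measures.

\begin{thmB}
Let $G$ be a regular datum such that $\BL(G)<\infty$.
Then $G$ has closed normal subgroups $G=M_0\supseteq M_1\supseteq\dots\supseteq M_r=M$ and a compact normal subgroup $L$ such that each $M_{i-1}/M_i$ is a H\"older datum, $M/(M\cap L)$ is nilpotent of class at most $J$, and
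\[
\BL(G)=\BL(M)\prod_i\BL(M_{i-1}/M_i).
\]
\end{thmB}

In particular, if $G$ has no nontrivial normal subgroup that is compact or abelian, then every Brascamp--Lieb inequality on $G$ is an iterated H\"older inequality.

For connected Lie groups, the only obstruction that the Lie algebras of $G$ and of its largest compact normal subgroup do not detect lies in a centre.

\begin{thmC}
Let $G$ be a regular datum of connected Lie groups, and let $K$ be the largest compact normal subgroup of $G$.
Then $\BL(G)$ is finite if and only if
\begin{enumerate}
\item $\delta(\Lie h)\le\delta(\Lie g)$ for all ideals $\Lie h$ of $\Lie g$;
\item the scaling condition holds for $\Lie g/\Lie k$; and
\item the datum $G/K$ satisfies \eqref{eq:rank} for all closed central subgroups $A\cong\Z^n$.
\end{enumerate}
In this case, if $K$ and all $\sigma_j(K)$ have measure $1$, then
\[
\BL(G)=\BL(\Lie g/\Lie k)\max_{K'}\rho(K'),
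\]
where $K'$ runs over the open subgroups of $K$ and $\rho$ is computed in $K$.
\end{thmC}

It follows that $\BL(G)=\BL(\Lie g)$ whenever $G$ and all $G_j$ are simply connected and solvable (Corollary \ref{cor:solv}).
This extends \cite[Theorem A]{CLL26}, and needs no dilations.

Our last result covers all discrete groups and all $p$-adic Lie groups.

\begin{thmD}
Let $G$ be a regular datum, where $G$ is totally disconnected.
If the compactness and rank conditions hold, then $\BL(G)$ is the supremum of $\rho(K)$ over all compact open subgroups $K$; otherwise it is infinite.
If $G$ is discrete and torsion-free and we use counting measures, then $\BL(G)=1$ if \eqref{eq:rank} holds for all finitely generated abelian subgroups, and $\BL(G)=\infty$ otherwise.
\end{thmD}

We use, and do not reprove, the known results for euclidean spaces, free abelian groups and compact Lie groups.

The paper is arranged as follows.
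Section \ref{sec:prelim} collects these results and the structure theory that we need.
In Section \ref{sec:normal}, we compare the constant of a group with those of a normal subgroup and its quotient, and prove Theorem B.
Section \ref{sec:nil} deals with nilpotent groups.
Theorem C is proved in Section \ref{sec:Lie}, and Theorems A and D in Section \ref{sec:general}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Induced data and local constants}
Let $G$ be a regular datum.
A closed subgroup $H$ carries the datum $H\to\overline{\sigma_j(H)}$, and the quotient by a closed normal subgroup $N$ carries the datum $\dot\sigma_j\colon G/N\to G_j/\overline{\sigma_j(N)}$.
Quotients, open subgroups and compact subgroups of $G$ are again regular data.
Haar measures are always chosen so that the quotient integral formula
\[
\int_Gf(x)\,\dd x=\int_{G/N}\int_Nf(xy)\,\dd y\,\dd\dot x
\]
holds in $G$, and likewise in each $G_j$.
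Unless we say otherwise, open subgroups carry the restricted measures, and compact normal subgroups that we factor out have measure $1$.
The rank condition passes to closed subgroups.
It also passes to quotients by compact normal subgroups, since such quotients do not change $\gamma$.

For a nonempty open subset $\Omega$ of $G$, let $\BL(G;\Omega)\in(0,\infty]$ be the best constant in \eqref{eq:BL} when the integral on the left is taken over arbitrary compact subsets of $\Omega$.
The \emph{local constant} $\BLloc(G)$ is the infimum of $\BL(G;\Omega)$ over all open neighbourhoods $\Omega$ of the identity $e$.
If $H$ is an open subgroup, then $\BL(G;H)=\BL(H)$.
By outer regularity, if $\BL(G;\Omega)$ is finite, then
\begin{equation}\label{eq:sets}
|E|\le\BL(G;\Omega)\prod_j|\sigma_j(E)|^{c_j}
\qquad\text{for all compact }E\subseteq\Omega .
\end{equation}

\begin{lem}\label{lem:regular}
If $\BLloc(G)<\infty$, then all $\sigma_j$ are open.
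If moreover they have dense images, then the datum is regular.
\end{lem}

\begin{proof}
By \eqref{eq:sets}, $|\sigma_j(E)|>0$ for all small compact neighbourhoods $E$ of $e$.
By the Steinhaus--Weil theorem, $\sigma_j(EE^{-1})$ is a neighbourhood of the identity.
So $\sigma_j$ is open, and its image is an open, hence closed, subgroup.
\end{proof}

\subsection{Linear data}
If $U\subseteq V\subseteq W$, then the function $\delta$ of the quotient datum $W/U$ takes the value $\delta(V)-\delta(U)$ at $V/U$.
The next lemma is standard linear algebra, of the kind used to construct Harder--Narasimhan filtrations.

\begin{lem}\label{lem:linear}
Let $W$ be a linear datum.
\begin{enumerate}
\item For all subspaces $U$ and $V$, we have $\delta(U)+\delta(V)\le\delta(U+V)+\delta(U\cap V)$.
\item Among the subspaces of a given subspace $W_0$ on which $\delta$ is greatest, there is a smallest one. If $W_0$ and all $\ell_j$ are defined over $\Q$, then so is this smallest maximiser.
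\item Let $W'$ be a second linear datum, with maps $\ell'_j$ and function $\delta'$. If $\phi\colon W\to W'$ is linear and $\phi(\ker\ell_j)\subseteq\ker\ell_j'$ for all $j$, then
\[
\delta(V)\le\delta(V\cap\ker\phi)+\delta'(\phi V).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $\ell_j(U\cap V)\subseteq\ell_jU\cap\ell_jV$.
It implies that an intersection of maximisers is a maximiser, so there is a smallest one.
In the rational case, apply this over $\C$.
The smallest complex maximiser is invariant under all field automorphisms of $\C$, so its reduced echelon basis is rational.
Its real points form the smallest real maximiser.

For (3), write $\ell'_j\phi=\phi_j\ell_j$ with $\phi_j$ linear.
Then $\phi_j$ maps $\ell_jV$ onto $\ell'_j\phi V$ and annihilates $\ell_j(V\cap\ker\phi)$.
Hence $\dim\ell_jV\ge\dim\ell_j(V\cap\ker\phi)+\dim\ell'_j\phi V$.
\end{proof}

If the $\ell_j$ are homomorphisms of Lie algebras, then inner automorphisms preserve their kernels, and so preserve $\delta$.
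The smallest maximiser in $W$ is then an ideal.
Thus the codimension condition need only be checked on ideals.

\subsection{Known cases}
We shall use the following results.

\begin{thm}\label{thm:known}
\leavevmode
\begin{enumerate}
\item For a linear datum $W$ and a bounded open neighbourhood $\Omega$ of $0$, the constant $\BL(W;\Omega)$ is finite if and only if the codimension condition holds \cite[Theorem 2.2]{BCCT10}.
\item For a regular datum of Lie groups, $\BLloc(G)=\BLloc(\Lie g)$ \cite[Theorem 3.13]{CLL26}.
\item For a regular datum of compact Lie groups whose Lie algebra satisfies the codimension condition, $\BL(G)$ is the maximum of $\rho(K')$ over the open subgroups $K'$ of $G$ \cite[Theorems C and E]{CLL26}.
\item For a datum of finitely generated free abelian groups with counting measures, $\BL(G)=1$ provided that $\rank A\le\sum_jc_j\rank\sigma_j(A)$ for all subgroups $A$ \cite[Theorem 1.4]{CDKSY}.
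\end{enumerate}
\end{thm}

Formula \eqref{eq:tri} follows from (1) and the identity $\BL(W;t\Omega)=t^{\delta(W)}\BL(W;\Omega)$.
In \cite{CLL26}, parts (2) and (3) are stated for data with trivial common kernel.
Part (2) holds in general, for the same reason: $\sigma_j\circ\exp=\exp\circ\,\dd\sigma_j$, and the Jacobians tend to $1$ at $0$.
In (3), one may factor out the common kernel, which preserves both the constant and the codimension condition.

\subsection{Some structure theory}
A locally compact group $H$ is \emph{almost connected} if its quotient by the identity component $H_e$ is compact.
For (S1)--(S3) below, see \cite{MZ55, Hoc65}; for (S4) and (S5), see \cite{HLM82} and \cite[Chapter II]{Rag72}.

\begin{itemize}
\item[(S1)] Every compact subgroup of a locally compact group $G$ lies in an open almost connected subgroup. (Its image in $G/G_e$ normalises a compact open subgroup, by van Dantzig's theorem and compactness.)
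\item[(S2)] An almost connected group $H$ has arbitrarily small compact normal subgroups $K_0$ such that $H/K_0$ is a Lie group. It has a largest compact normal subgroup $K$, and $H/K$ is a Lie group with finitely many components and no nontrivial compact normal subgroup.
\item[(S3)] A closed normal subgroup $N$ of a Lie group with finitely many components is compactly generated. If it is not compact, then it contains a closed copy of $\Z$. (Indeed, $N/N_e$ has a finitely generated abelian subgroup of finite index, and a noncompact connected Lie group contains a closed copy of $\R$.)
\item[(S4)] A compactly generated nilpotent locally compact group $M$ has a largest compact subgroup $K$. The quotient $M/K$ has no nontrivial compact subgroup, and it is a closed cocompact subgroup of a simply connected nilpotent Lie group.
\item[(S5)] Let $M$ be a closed cocompact subgroup of a simply connected nilpotent Lie group $\exp W$. Then $\log M$ spans $W$, and homomorphisms from $M$ to simply connected nilpotent Lie groups extend uniquely to $\exp W$. Further, $M_e=\exp\Lie n$ for an ideal $\Lie n$, and $\Gamma=M/M_e$ is a lattice in $\exp(W/\Lie n)$. The $\Q$-span of $\log\Gamma$ is a rational structure on $W/\Lie n$, and every rational vector has a nonzero multiple in $\log\Gamma$.
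\end{itemize}

\section{The Brascamp--Lieb constant and normal subgroups}\label{sec:normal}

The first inequality in the next lemma is essentially \cite[Theorem 3.3]{CLL26}.
The second is a partial converse.
Its proof, and the use that we make of it in Proposition \ref{prop:reduce}, extend the treatment of the index $p_k=1$ in \cite[Proposition 3.10]{CLL26}.

\begin{lem}\label{lem:sandwich}
Let $G$ be a regular datum, $N$ a closed normal subgroup and $\Omega$ an open neighbourhood of $e$.
Then, with the convention that $\infty\cdot0=0$,
\begin{gather}
\BL(G)\le\BL(N)\,\BL(G/N),\label{eq:upper}\\
\BL(N;\Omega\cap N)\,\BLloc(G/N)\le\BL(G;\Omega).\label{eq:lower}
\end{gather}
If $N$ is compact, then $\BL(G/N)\le\BL(G)$.
\end{lem}

\begin{proof}
Write $N_j=\overline{\sigma_j(N)}$.
For \eqref{eq:upper}, apply the inequality for $N$ on each coset of $N$, and then the inequality for $G/N$ to the functions $\dot x\mapsto\int_{N_j}f_j(xy)\,\dd y$.
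The last assertion follows by testing on $N_j$-invariant functions.

For \eqref{eq:lower}, take nonnegative $\phi_j\in C_c(N_j)$ and extend them to nonnegative functions in $C_c(G_j)$.
Take $\chi\in C_c(G)$, supported in $\Omega$, with $0\le\chi\le1$.
The functions
\[
\Psi(\dot x)=\int_N\chi(xy)\prod_j\phi_j(\sigma_j(xy))^{c_j}\,\dd y
\qquad\text{and}\qquad
\Psi_j(\dot x)=\int_{N_j}\phi_j(xy)\,\dd y
\]
are continuous on $G/N$ and $G_j/N_j$.
Suppose that $0<\varepsilon<\Psi(e)$.
Choose open neighbourhoods $V_j$ of $e$ in $G_j/N_j$ on which $\Psi_j\le\Psi_j(e)+\varepsilon$.
Then choose a compact neighbourhood $U$ of $e$ in $G/N$ on which $\Psi\ge\Psi(e)-\varepsilon$ and such that $\dot\sigma_j(U)\subseteq V_j$ for all $j$.

Let $g_j\in C_c(G_j/N_j)$ be nonnegative and supported in $V_j$.
Testing on $f_j(x)=\phi_j(x)g_j(\dot x)$ gives
\[
(\Psi(e)-\varepsilon)\int_U\prod_j(g_j\circ\dot\sigma_j)^{c_j}
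\le\BL(G;\Omega)\prod_j(\Psi_j(e)+\varepsilon)^{c_j}\prod_j\Bigl(\int g_j\Bigr)^{c_j}.
\]
The restriction on the support of $g_j$ may be removed by multiplying by a cut-off function equal to $1$ on $\dot\sigma_j(U)$.
Letting $\varepsilon\to0$, we obtain
\[
\Psi(e)\,\BLloc(G/N)\le\BL(G;\Omega)\prod_j\Psi_j(e)^{c_j}.
\]
Now take the supremum over $\chi$ and the $\phi_j$.
\end{proof}

Next we prove the easy half of Theorem A.

\begin{lem}\label{lem:necessary}
For every regular datum, $\BLg(G)\le\BL(G)$.
If $\BL(G)<\infty$, then the compactness and rank conditions hold.
\end{lem}

\begin{proof}
If $K\in\mathcal K(G)$, then Theorem \ref{thm:known}(2) and Lemma \ref{lem:sandwich} give
\[
\BLloc(\Lie g^K)\le\BL(\Nor(K)/K)\le\BL(\Nor(K))\le\BL(G).
\]

Suppose that $\BL(G)<\infty$, and let $U$ be a compact neighbourhood of $e$.
If $G^S$ is not compact, then there are $x_1,x_2,\dots\in G^S$ such that the sets $x_iU$ are disjoint.
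Let $E$ be the union of the first $m$ of these sets.
Then $|E|=m|U|$, while $|\sigma_j(E)|\le m|\sigma_j(U)|$ for $j\in S$ and $\sigma_j(E)=\sigma_j(U)$ for $j\notin S$.
Letting $m\to\infty$ in \eqref{eq:sets}, we find that $c(S)\ge1$.

Now let $A$ be a closed subgroup with a compact normal subgroup $K$ such that $A/K\cong\Z^n$.
Lift a basis to $a_1,\dots,a_n\in A$, and let $P_m$ be the set of all products $a_1^{k_1}\cdots a_n^{k_n}$ with $0\le k_i<m$.
Since $K$ is open in $A$, we may take $U$ so small that $UU^{-1}\cap A\subseteq K$.
Then $|P_mU|=m^n|U|$.

Put $A_j=\overline{\sigma_j(A)}$.
The group $A_j/\sigma_j(K)$ is abelian and compactly generated, so $A_j$ has a compact normal subgroup with quotient $\R^a\times\Z^b$.
In this quotient, $\sigma_j(P_m)$ lies in a ball of radius $O(m)$.
Hence $\sigma_j(P_m)$ is covered by $O(m^{\gamma(A_j)})$ left translates of a fixed compact set, and $|\sigma_j(P_mU)|=O(m^{\gamma(A_j)})$.
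Thus \eqref{eq:sets} implies \eqref{eq:rank}.
\end{proof}

The bounds \eqref{eq:upper} and \eqref{eq:lower} match when the quotient has equal local and global constants.
H\"older data have this property.

\begin{lem}\label{lem:Holder}
Let $G$ be a regular datum such that $\BLloc(G)<\infty$.
Suppose that $c(S)\ge1$ and that $\sigma_j$ is injective for all $j\in S$.
Then $G$ is a H\"older datum, and $\BL(G)=\BLloc(G)$.
\end{lem}

\begin{proof}
The conclusion does not depend on the Haar measures, so we may assume that $\sigma_j$ preserves measure for all $j\in S$.
By \eqref{eq:sets}, the quantity
\[
|E|^{c(S)-1}\prod_{k\notin S}|\sigma_k(E)|^{c_k}
\]
is bounded away from $0$ as the compact neighbourhood $E$ shrinks to $\{e\}$.
Points have measure $0$ in a nondiscrete group.
Hence $G_k$ is discrete for all $k\notin S$, and $G$ is discrete if $c(S)>1$.

Give these $G_k$ counting measure, and do the same for $G$ and its copies $G_j$ if $c(S)>1$.
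For $k\notin S$, we have $f_k\le\int f_k$ pointwise.
H\"older's inequality, together with the nesting of the $\ell^p$ spaces if $c(S)>1$, now shows that $\BL(G)\le1$.
Applying \eqref{eq:sets} to small $E$ shows that $\BLloc(G)\ge1$.
\end{proof}

The next proposition is the heart of the paper.
It assumes only that the local constant is finite.

\begin{prop}\label{prop:reduce}
Let $G$ be a regular datum that satisfies the compactness condition, and suppose that $\BLloc(G)<\infty$.
Then $G$ has closed normal subgroups $G=M_0\supseteq\dots\supseteq M_r=M$ and a compact normal subgroup $L$ such that each $M_i$ is regular, each $M_{i-1}/M_i$ is a H\"older datum, and $M/(M\cap L)$ is nilpotent of class at most $J$.
If the Haar measures of the $M_i$ are scaled so that every $\BL(M_{i-1}/M_i)$ is $1$, then
\begin{equation}\label{eq:reduce}
\BL(M)=\BL(G)
\qquad\text{and}\qquad
\BL(M;\Omega\cap M)\le\BL(G;\Omega)
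\end{equation}
for all open neighbourhoods $\Omega$ of $e$.
\end{prop}

\begin{proof}
Let $S_1,\dots,S_r$ be all the sets $S$ such that $c(S)\ge1$.
Define $M_i$ to be the closed subgroup generated by the groups $M_{i-1}\cap\ker\sigma_j$, where $j\in S_i$.
By induction, $M_i$ is normal in $G$.

Suppose that $M_{i-1}$ is regular and has finite local constant.
By \eqref{eq:lower}, $\BLloc(M_{i-1}/M_i)$ is finite.
If $j\in S_i$, then $M_i$ contains the kernel of the quotient map $M_{i-1}\to\sigma_j(M_{i-1})$.
So $\sigma_j(M_i)$ is closed, and $\dot\sigma_j$ is injective on $M_{i-1}/M_i$.
By Lemma \ref{lem:Holder}, $M_{i-1}/M_i$ is a H\"older datum whose local and global constants agree.
We scale the measure of $M_i$ to make both equal to $1$.
Lemma \ref{lem:sandwich} then gives
\[
\BL(M_{i-1})\le\BL(M_i)
\qquad\text{and}\qquad
\BL(M_i;\Omega\cap M_i)\le\BL(M_{i-1};\Omega\cap M_{i-1}).
\]
In particular, $\BLloc(M_i)<\infty$, and $M_i$ is regular by Lemma \ref{lem:regular}.
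This completes the inductive step.
Combining the inequalities, and taking $\Omega=G$ to get $\BL(M)\le\BL(G)$, we obtain \eqref{eq:reduce}.

Let $L$ be the product of the groups $G^S$ for which $c(S)<1$.
These are compact and normal, so $L$ is too.
For $0\le k\le J$, let $F_k$ be the closed normal subgroup generated by $L$ and all $G^S$ such that $S$ has at most $k$ elements.
Then $F_0=L$ and $F_J=G$.
We claim that
\begin{equation}\label{eq:flag}
[M,F_k]\subseteq F_{k-1}\qquad(1\le k\le J).
\end{equation}

It suffices to show that $M$ centralises $G^S$ modulo $F_{k-1}$ when $S$ has $k$ elements and $c(S)\ge1$, since the other generating subgroups of $F_k$ lie in $F_{k-1}$.
For $j\in S$, both $\ker\sigma_j$ and $G^S$ are normal, so
\[
[\ker\sigma_j,G^S]\subseteq\ker\sigma_j\cap G^S=G^{S\setminus\{j\}}\subseteq F_{k-1}.
\]
Thus the centraliser of $G^S$ modulo $F_{k-1}$ is a closed subgroup that contains $\ker\sigma_j$ for all $j\in S$.
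Since $S=S_i$ for some $i$, it contains $M_i$, and hence $M$.
This proves \eqref{eq:flag}.
It follows that all commutators of length $J+1$ in $M$ lie in $L$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{lem:necessary}, Proposition \ref{prop:reduce} applies.
The product formula is the first part of \eqref{eq:reduce}, written in a form that does not depend on the measures of the $M_i$.
\end{proof}

\section{The Brascamp--Lieb constant on nilpotent groups}\label{sec:nil}

We show that, for nilpotent groups without compact subgroups, the rank condition forces the global constant to equal the local one.
The idea is that commutator maps respect the datum, and so move any failure of the dimension inequalities into the centre.

\begin{lem}\label{lem:unipotent}
Let $W$ be a linear datum, and let $\Phi$ be a set of linear maps of $W$ that preserve every $\ker\ell_j$.
Suppose that all sufficiently long products of elements of $\Phi$ vanish.
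If $\delta$ is positive on some subspace, then it is positive on a subspace annihilated by $\Phi$.
\end{lem}

\begin{proof}
Let $d(V)$ be the least $k$ such that all products of $k$ elements of $\Phi$ annihilate $V$.
Among the subspaces $V$ with $\delta(V)>0$, choose one that minimises $\dim V+d(V)$.
If $\phi\in\Phi$ and $\phi V\ne\{0\}$, then this sum is smaller for both $V\cap\ker\phi$ and $\phi V$.
By Lemma \ref{lem:linear}(3), $\delta$ is positive on one of these subspaces, which is a contradiction.
\end{proof}

Case (i) of the next result is used for Theorem A, and case (ii) for Theorem C.

\begin{prop}\label{prop:nil}
Let $G$ be a regular datum.
Let $M$ be a compactly generated nilpotent closed normal subgroup of $G$, with no nontrivial compact subgroup, such that $\BLloc(M)<\infty$.
Suppose that \eqref{eq:rank} holds for all closed subgroups $A\cong\Z^n$ of $M$ that are central in $G$.
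Suppose also that either
\begin{itemize}
\item[(i)] $G=M$, or
\item[(ii)] $G$ is a connected Lie group and $\Lie g$ satisfies the BCCT conditions.
\end{itemize}
Then $\BL(M)=\BLloc(M)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:regular} and (S4), $M$ is regular, and $M$ and the groups $M_j=\sigma_j(M)$ are compactly generated nilpotent Lie groups.
Let $K_j$ be the largest compact subgroup of $M_j$.
Embed $M$ and $M_j/K_j$ cocompactly in simply connected nilpotent groups $\exp W$ and $\exp W_j$.
By (S5), the maps $M\to M_j/K_j$ induce surjective Lie algebra homomorphisms $\ell_j\colon W\to W_j$.
In this proof, $\delta$ refers to these maps.

Let $N=\exp\Lie n$ be the identity component of $M$, and let $\Gamma=M/N$.
The identity component of $M_j/K_j$ is $\exp(\ell_j\Lie n)$.
Hence the induced maps $\dot\ell_j\colon W/\Lie n\to W_j/\ell_j\Lie n$ are defined over $\Q$, for the rational structures in (S5).
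We write $\dot\delta$ for the function associated with the $\dot\ell_j$.

Conjugation by $g\in G$ induces compatible automorphisms of $M$ and all $M_j/K_j$.
It therefore induces an automorphism $\alpha_g$ of $W$ that preserves $\Lie n$ and every $\ker\ell_j$, and acts rationally on $W/\Lie n$.
Let $\Phi=\{\alpha_g-I:g\in G\}$, and let $F$ be the common kernel of $\Phi$.
Then $F$ is central in $W$, and $M\cap\exp F$ is central in $G$.
We observe that
\begin{equation}\label{eq:central}
\delta(V)\le0\quad\text{if $V\subseteq F$ and $V$ has a basis in $\log M$.}
\end{equation}
Indeed, the exponentials of such a basis generate a closed central subgroup $A\cong\Z^{\dim V}$.
The image of $\overline{\sigma_j(A)}$ in $M_j/K_j$ is a closed subgroup of the vector group $\exp(\ell_jV)$, so $\gamma(\overline{\sigma_j(A)})\le\dim\ell_jV$.
Now apply \eqref{eq:rank}.

\smallskip
\emph{Step 1: the identity component.}
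We claim that $\delta(V)\le0$ for all $V\subseteq\Lie n$.
In case (i), long products of elements of $\Phi$ vanish because $W$ is nilpotent.
The claim then follows from Lemma \ref{lem:unipotent}, applied in $\Lie n$, and \eqref{eq:central}.

In case (ii), the identity component of $K_j$ is a normal torus of the connected group $G_j$, and so is central.
If $x\in\Lie n$ and $\ell_jx=0$, then $\dd\sigma_j(x)$ is tangent to this torus, whence $\dd\sigma_j(\phi x)=0$ for all $\phi\in\Phi$.
So Lemma \ref{lem:linear}(3) applies to $\phi\colon\Lie n\to\Lie g$, where $\Lie g$ carries the maps $\dd\sigma_j$.
By the BCCT conditions for $\Lie g$, it gives $\delta(V)\le\delta(V\cap\ker\phi)$.
Iterating, we find that $\delta(V)\le\delta(V\cap F)$, and the claim again follows from \eqref{eq:central}.

Since $\BLloc(M)<\infty$, we have $\dim M\ge\sum_jc_j\dim M_j$, by Theorem \ref{thm:known}(2) and \eqref{eq:tri}.
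Further, $\dim\ell_j\Lie n=\dim M_j-\dim K_j$.
Thus
\[
0\ge\delta(\Lie n)=\dim M-\sum_jc_j\dim M_j+\sum_jc_j\dim K_j\ge\sum_jc_j\dim K_j .
\]
Hence $\delta(\Lie n)=0$ and all $K_j$ are finite.
On $\Lie n$, we may therefore identify $\ell_j$ with $\dd\sigma_j$, and the BCCT conditions hold there.
The connected nilpotent groups $\sigma_j(N)$ contain no nontrivial torus, so they are simply connected.
The exponential maps of $N$ and $\sigma_j(N)$ are then measure-preserving homeomorphisms that intertwine $\dd\sigma_j$ and $\sigma_j$.
Consequently
\begin{equation}\label{eq:N}
\BL(N)=\BL(\Lie n)=\BLloc(\Lie n)=\BLloc(M).
\end{equation}

\smallskip
\emph{Step 2: $\dot\delta\le0$ on all subspaces of $W/\Lie n$.}
Suppose not.
Then $\dot\delta$ is positive on a subspace of the common kernel $F'$ of $\Phi$ in $W/\Lie n$.
In case (i), this follows from Lemma \ref{lem:unipotent}.
In case (ii), it holds because the connected group $G$ acts trivially on $\Gamma$, so that $F'=W/\Lie n$.

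The space $F'$ is rational.
Let $U$ be the smallest maximiser of $\dot\delta$ in $F'$, which is rational by Lemma \ref{lem:linear}(2).
Let $P$ be the preimage of $U$ in $W$, so that $\delta(P)=\dot\delta(U)>0$.
Every $\phi\in\Phi$ maps $P$ into $\Lie n$, where $\delta\le0$.
By repeated use of Lemma \ref{lem:linear}(3), the space $V=P\cap F$ satisfies $\delta(V)\ge\delta(P)$.
By Lemma \ref{lem:linear}(1) and Step 1,
\[
\delta(V+\Lie n)\ge\delta(V)+\delta(\Lie n)-\delta(V\cap\Lie n)\ge\delta(V)\ge\delta(P).
\]
Thus $(V+\Lie n)/\Lie n$ is a maximiser of $\dot\delta$ contained in $U$, and so it is equal to $U$.

Take a basis of $U$ in $\log\Gamma$, lift it to $V$, and adjoin a basis of $V\cap\Lie n$.
Since $M$ is the full preimage of $\Gamma$ in $\exp W$, this gives a basis of $V$ in $\log M$.
As $\delta(V)>0$, this contradicts \eqref{eq:central}.

\smallskip
\emph{Step 3: the component group.}
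Give $\Gamma$ and the groups $\Gamma_j=M_j/\sigma_j(N)$ counting measure.
Let $\pi_j\colon\Gamma_j\to W_j/\ell_j\Lie n$ be the natural map to $\exp(W_j/\ell_j\Lie n)$ followed by the logarithm.
Given finitely supported $f_j\ge0$ on $\Gamma_j$, let $h_j(y)$ be the sum of $f_j$ over $\pi_j^{-1}(y)$.
Then $\sum h_j=\sum f_j$, and
\[
f_j(\dot\sigma_j(x))\le h_j(\dot\ell_j(\log x))\qquad\forall x\in\Gamma .
\]
For a finite set $E\subseteq\Gamma$, let $\Lambda$ be the additive group generated by $\log E$.
It consists of rational vectors, so the rank of each subgroup of $\Lambda$ is the dimension of its real span.
By Step 2, Theorem \ref{thm:known}(4) applies to $\Lambda$ and the $\dot\ell_j$.
Hence
\[
\sum_{x\in E}\prod_jf_j(\dot\sigma_j(x))^{c_j}
\le\sum_{y\in\Lambda}\prod_jh_j(\dot\ell_jy)^{c_j}
\le\prod_j\Bigl(\sum f_j\Bigr)^{c_j},
\]
and $\BL(\Gamma)\le1$.
Finally, $\BL(M)\le\BL(N)\BL(\Gamma)\le\BLloc(M)$, by \eqref{eq:upper} and \eqref{eq:N}.
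\end{proof}

\section{The Brascamp--Lieb constant on Lie groups}\label{sec:Lie}

We now combine the last two sections.

\begin{prop}\label{prop:Lie}
Let $G$ be a regular datum such that $\BLloc(G)<\infty$, where $G$ is a Lie group with finitely many components and no nontrivial compact normal subgroup.
Suppose that either
\begin{itemize}
\item[(i)] the rank condition holds, or
\item[(ii)] $G$ is connected, $\Lie g$ satisfies the BCCT conditions, and \eqref{eq:rank} holds for all closed central subgroups $A\cong\Z^n$.
\end{itemize}
Then $\Lie g$ satisfies the BCCT conditions, and $\BL(G)=\BLloc(G)=\BL(\Lie g)$.
\end{prop}

\begin{proof}
We first check the compactness condition.
Suppose that $c(S)<1$.
In case (ii), the Lie algebra $V$ of $G^S$ satisfies $(1-c(S))\dim V\le\delta(V)\le0$, so $G^S$ is discrete and hence central.
In either case, if $G^S$ were not compact, then by (S3) it would contain a closed subgroup $A\cong\Z$, and \eqref{eq:rank} would give $1\le c(S)$.

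So Proposition \ref{prop:reduce} applies, and $L$ is trivial.
The group $M$ is nilpotent, and is compactly generated by (S3).
Its largest compact subgroup is normal in $G$, and so is trivial.
By \eqref{eq:reduce}, $\BLloc(M)\le\BLloc(G)$.
We apply Proposition \ref{prop:nil}, with ambient group $M$ in case (i) and $G$ in case (ii), and obtain
\[
\BL(G)=\BL(M)=\BLloc(M)\le\BLloc(G)\le\BL(G).
\]
In particular, $\BLloc(\Lie g)=\BLloc(G)$ is positive and finite.
The remaining assertions follow from \eqref{eq:tri}.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that $\BL(G)$ is finite.
Then so is $\BLloc(\Lie g)$, which gives (1).
Further, $\BL(G/K)$ is finite by Lemma \ref{lem:sandwich}.
So $G/K$ satisfies the rank condition, by Lemma \ref{lem:necessary}, and this gives (3).
Condition (2) follows from case (i) of Proposition \ref{prop:Lie}.

Conversely, suppose that (1)--(3) hold.
By the remark after Lemma \ref{lem:linear}, $\Lie g$ satisfies the codimension condition, and $\delta(\Lie k)=\delta(\Lie g)$ by (2).
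Hence $\Lie k$ satisfies the codimension condition and $\Lie g/\Lie k$ satisfies the BCCT conditions.
By case (ii) of Proposition \ref{prop:Lie},
\[
\BL(G/K)=\BLloc(G/K)=\BL(\Lie g/\Lie k)<\infty .
\]
Lemma \ref{lem:sandwich} now shows that $\BL(G)=\BL(K)\BL(\Lie g/\Lie k)$, and Theorem \ref{thm:known}(3) evaluates $\BL(K)$.
\end{proof}

\begin{cor}\label{cor:solv}
For a regular datum of connected, simply connected solvable Lie groups, $\BL(G)=\BL(\Lie g)$, whether or not these constants are finite.
\end{cor}

\begin{proof}
Here $K$ is trivial.
By Theorem C, it suffices to deduce \eqref{eq:rank} for discrete central subgroups $A$ from the BCCT conditions.
By a theorem of Chevalley \cite{Che41}, $A$ is generated by the exponentials of a basis of an abelian subalgebra $V$, and $\gamma(A)=\dim V$.
Analytic subgroups of $G_j$ are closed and simply connected \cite[Section 3.18]{Var84}.
So $\exp(\dd\sigma_jV)$ is a closed vector subgroup of $G_j$, and it is spanned by $\sigma_j(A)$.
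Hence $\gamma(\overline{\sigma_j(A)})=\dim\dd\sigma_jV$, and \eqref{eq:rank} is the inequality $\delta(V)\le0$.
\end{proof}

\section{The Brascamp--Lieb constant on locally compact groups}\label{sec:general}

We first bound the constant on open almost connected subgroups.

\begin{prop}\label{prop:almost}
Let $G$ be a regular datum that satisfies the rank condition.
Then $\BL(H)\le\BLg(G)$ for every open almost connected subgroup $H$.
\end{prop}

\begin{proof}
We may assume that $\BLg(G)<\infty$.
Let $K$ be the largest compact normal subgroup of $H$.
Then $K\in\mathcal K(G)$, so the number $\beta=\BLloc(H/K)=\BLloc(\Lie g^K)$ is finite.
By (S2) and Proposition \ref{prop:Lie}, $\beta=\BL(H/K)>0$.
By \eqref{eq:upper}, it suffices to show that $\beta\,\BL(K)\le\BLg(G)$.

Let $K_0$ be a compact normal subgroup of $H$ such that $H/K_0$ is a Lie group.
Then $K_0\subseteq K$.
As $K_0$ shrinks, the averages of a continuous function on $\sigma_j(K)$ over the cosets of $\sigma_j(K_0)$ converge uniformly to that function.
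Thus $\BL(K)=\sup_{K_0}\BL(K/K_0)$, and we need only bound $\beta\,\BL(K/K_0)$.

Since $K_0\in\mathcal K(G)$, applying \eqref{eq:lower} in $H/K_0$ gives
\[
\BLloc(K/K_0)\,\beta\le\BLloc(H/K_0)\le\BLg(G)<\infty .
\]
So the Lie algebra of $K/K_0$ satisfies the codimension condition.
By Theorem \ref{thm:known}(3), there is an open subgroup $K'$ of $K$, containing $K_0$, such that
\[
\BL(K/K_0)=[K:K']^{-1}\prod_j[\sigma_j(K):\sigma_j(K')]^{c_j}.
\]
The identity component of $H/K_0$ acts trivially on the component group of $K/K_0$, and so normalises $K'/K_0$.
Hence $K'\in\mathcal K(G)$.
The linear datum $\Lie g^{K'}$ is the same as $\Lie g^K$, except that the measure on the domain is divided by $[K:K']$ and that on the $j$th codomain is divided by $[\sigma_j(K):\sigma_j(K')]$.
Therefore
\[
\beta\,\BL(K/K_0)=\BLloc(\Lie g^{K'})\le\BLg(G).\qedhere
\]
\end{proof}

We are ready for the main theorem, which we recall.

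\begin{thmA}
Let $G$ be a regular datum of locally compact groups.
If the compactness and rank conditions hold, then $\BL(G)=\BLg(G)$.
If either condition fails, then $\BL(G)=\infty$.
\end{thmA}

\begin{proof}
By Lemma \ref{lem:necessary}, it remains to show that $\BL(G)\le\BLg(G)$ when both conditions hold and $\BLg(G)<\infty$.
By (S1) and Proposition \ref{prop:almost}, $\BLloc(G)<\infty$.
Let $M$ and $L$ be as in Proposition \ref{prop:reduce}, so that $\BL(G)=\BL(M)$.
Every compact subset of $M$ lies in a compactly generated open subgroup $M'$ of $M$.
So it suffices to show that $\BL(M')\le\BLg(G)$ for each such $M'$.

Apply (S4) to $M'/(M'\cap L)$.
We obtain a compact normal subgroup $K$ of $M'$ such that $M'/K$ is compactly generated and nilpotent and has no nontrivial compact subgroup.
By (S1), $K$ lies in an open almost connected subgroup $H$ of $G$.
By \eqref{eq:lower}, \eqref{eq:reduce} and Proposition \ref{prop:almost},
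\[
\BL(K)\,\BLloc(M'/K)\le\BL(M';H\cap M')\le\BL(M;H\cap M)\le\BL(G;H)\le\BLg(G).
\]
In particular, $\BLloc(M'/K)$ is finite.
The datum $M'/K$ inherits the rank condition, so $\BL(M'/K)=\BLloc(M'/K)$ by case (i) of Proposition \ref{prop:nil}.
Finally, by \eqref{eq:upper},
\[
\BL(M')\le\BL(K)\,\BL(M'/K)=\BL(K)\,\BLloc(M'/K)\le\BLg(G).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem D]
If $G$ is totally disconnected and $K\in\mathcal K(G)$, then the Lie group $\Nor(K)/K$ is totally disconnected, and hence discrete.
So $\mathcal K(G)$ is the set of compact open subgroups, and the first assertion is Theorem A.

If $G$ is discrete and torsion-free, then $\BLg(G)=\rho(\{e\})=1$, and the compact-by-$\Z^n$ subgroups are the finitely generated abelian subgroups.
Further, the rank condition implies the compactness condition: a nontrivial element of $G^S$ generates a copy of $\Z$, for which \eqref{eq:rank} gives $c(S)\ge1$.
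\end{proof}

We end by showing that each requirement for finiteness in Theorem A is needed.
Finiteness of $\BLg(G)$ is not automatic: take two copies of the identity map of $\T$, with $p_1=p_2=1$.

\begin{example}\label{ex:1}
Let $G$ be an infinite discrete group all of whose nontrivial proper subgroups have the same prime order $q$; such groups were constructed by Ol'shanskii \cite{Ols91}.
Take $J=1$, let $\sigma_1$ be the identity map, and let $p_1=2$.
The rank condition holds trivially, and $\BLg(G)=q^{1/2}$.
However, the compactness condition fails, and $\BL(G)=\infty$.
\end{example}

\begin{example}\label{ex:2}
Fix an irrational number $\theta$, and let $G=\T\times\Z^2$ with the product
\[
(z,m,n)(z',m',n')=(zz'e^{2\pi i\theta mn'},\,m+m',\,n+n').
\]
Let $\sigma_1$ be the identity map, let $\sigma_2$, $\sigma_3$ and $\sigma_4$ send $(z,m,n)$ to $m$, $n$ and $m+n$, and let all $p_j$ be $3$.
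Any two kernels have compact intersection, so the compactness condition holds.
The compact subgroups are $\T$ and its finite subgroups.
With the standard measures, $\T$ contributes $1$ to $\BLg(G)$ and the finite subgroups contribute $0$.

The image in $\Z^2$ of an abelian subgroup has rank at most $1$.
If the rank is $1$, then at least three of the four images have $\gamma=1$.
So \eqref{eq:rank} holds for all closed abelian subgroups.
But for $A=G$, it reads $2\le5/3$, and so $\BL(G)=\infty$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BCCT08} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008), 1343--1415.

\bibitem{BCCT10} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{Finite bounds for H\"older--Brascamp--Lieb multilinear inequalities}, Math. Res. Lett. \textbf{17} (2010), 647--666.

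\bibitem{BC24} J. Bennett and M. G. Cowling, \emph{Brascamp--Lieb inequalities on locally compact abelian groups}, arXiv:2412.11514.

\bibitem{BJ22} J. Bennett and E. Jeong, \emph{Fourier duality in the Brascamp--Lieb inequality}, Math. Proc. Cambridge Philos. Soc. \textbf{173} (2022), 387--409.

\bibitem{BL76} H. J. Brascamp and E. H. Lieb, \emph{Best constants in Young's inequality, its converse, and its generalization to more than three functions}, Adv. Math. \textbf{20} (1976), 151--173.

\bibitem{Che41} C. Chevalley, \emph{On the topological structure of solvable groups}, Ann. of Math. (2) \textbf{42} (1941), 668--675.

\bibitem{Chr13} M. Christ, \emph{The optimal constants in H\"older--Brascamp--Lieb inequalities for discrete Abelian groups}, arXiv:1307.8442.

\bibitem{CDKSY} M. Christ, J. Demmel, N. Knight, T. Scanlon and K. Yelick, \emph{On H\"older--Brascamp--Lieb inequalities for torsion-free discrete Abelian groups}, arXiv:1510.04190.

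\bibitem{CLL26} M. G. Cowling, J. Li and C.-W. Liang, \emph{The Brascamp--Lieb inequality on compact Lie groups and its extinction on homogeneous Lie groups}, arXiv:2602.10647.

\bibitem{Hoc65} G. Hochschild, \emph{The Structure of Lie Groups}, Holden-Day, San Francisco, 1965.

\bibitem{HLM82} K. H. Hofmann, J. R. Liukkonen and M. W. Mislove, \emph{Compact extensions of compactly generated nilpotent groups are pro-Lie}, Proc. Amer. Math. Soc. \textbf{84} (1982), 443--448.

\bibitem{Joh26} B. Johnsrude, \emph{Discrete nonlinear H\"older--Brascamp--Lieb inequalities: a local approach}, arXiv:2607.21864.

\bibitem{Lieb90} E. H. Lieb, \emph{Gaussian kernels have only Gaussian maximizers}, Invent. Math. \textbf{102} (1990), 179--208.

\bibitem{MZ55} D. Montgomery and L. Zippin, \emph{Topological Transformation Groups}, Interscience, New York, 1955.

\bibitem{Ols91} A. Yu. Ol'shanskii, \emph{Geometry of Defining Relations in Groups}, Kluwer, Dordrecht, 1991.

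\bibitem{Rag72} M. S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, Berlin, 1972.

\bibitem{Var84} V. S. Varadarajan, \emph{Lie Groups, Lie Algebras, and Their Representations}, Springer, New York, 1984.

\bibitem{WY26} J. Wu and F. Yang, \emph{Sharp Young inequalities on locally compact groups}, arXiv:2612.03250.

\end{thebibliography}

\end{document}
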